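\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\a{\mathrm{a}}
\def\b{\mathrm{b}}
\def\rF{\mathrm{F}}
\def\rf{\mathrm{f}}
\def\cK{\mathcal{K}}
\def\cD{\mathcal{D}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}
\def\fl#1{\lfloor #1\rfloor}

\begin{document}
\title[Critical curves of all generations]{Critical curves of all generations for a piecewise linear map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a family of area-preserving maps which are linear on two half-planes, and the curves in parameter space along which an orbit joins the two boundary rays. We determine all symbolic codes of such curves in the first quadrant, where only the first generation was known, and show that one code may be legal on arbitrarily many disjoint arcs. We then prove that the maps of finite order are dense among those with a bounded orbit, and that the spectrum of every nonlinear member of the family is a Cantor set of positive measure. This settles conjectures of Beardon, Bullett and Rippon, and of Lagarias and Rains.
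\end{abstract}
\maketitle

\section{Introduction}\label{section:Introduction}

The recurrence $x_{t+1}=\phi(x_t)-x_{t-1}$, with $\phi$ linear on each half-line, defines a two-parameter family of area-preserving homeomorphisms of the plane:
\begin{equation}\label{eq:F}
\rF(x,y)=(\phi(x)-y,x),\qquad
\phi(x)=\begin{cases}\a x& x\geqslant 0\\ \b x& x\leqslant 0.\end{cases}
\end{equation}
This family has been investigated in \cite{Herman,BBR,LR1,LR2,LR3,RSV}. The map acts as
$A=\left(\begin{smallmatrix}\a&-1\\1&0\end{smallmatrix}\right)$ on the right half-plane and as
$B=\left(\begin{smallmatrix}\b&-1\\1&0\end{smallmatrix}\right)$ on the left one, so that orbits are coded by words in two letters $a,b$. The half-planes are separated by the \textbf{boundary rays} $L^\pm$, through $(0,\pm1)$. The action of $\rF$ on rays is a circle map, with a rotation number $\theta=\theta(\a,\b)$.

A \textbf{critical curve} is a locus of parameters at which an orbit segment with a prescribed code, the critical word, leads from one boundary ray to the other. Roberts, Saito and Vivaldi \cite{RSV} showed that such a word can be legal (that is, agree with the dynamics) on only one branch of its algebraic curve, and that the legal arcs of this branch end at intersections with other critical curves. Their concluding result \cite[theorem 18]{RSV} constructs the critical curves of the \textbf{first generation} in the first quadrant of parameter space. The words are
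\begin{equation}\label{eq:FirstGeneration}
(a^{\kappa+1}b^\ell)^ma^\kappa,\qquad a^{\kappa+1}(b^\ell a^\kappa)^m,
\end{equation}
together with their images under exchange of letters. That paper leaves open the general form of a critical word, and whether a word has a unique legal arc. The analogous curves for rigid rotations are the subject of \cite{RSV2}.

Critical curves also bear on several older questions. Put $\mu=(\a-\b)/2$ and $\nu=(\a+\b)/2$. Let $\Omega$ be the set of parameters for which $\rF$ has a non-zero bounded orbit, and let $\Sigma_\mu$ be its section at fixed $\mu$, viewed as a set of values of $\nu$. Up to the substitution $E=2-\nu$, this is the spectrum studied by Lagarias and Rains \cite{LR3}.
\begin{enumerate}
\item[i)] Beardon, Bullett and Rippon \cite{BBR} conjectured that the maps of finite order are dense among those with all orbits bounded. Conjecture A of \cite{LR2} states that the maps which have finite order or a piecewise conic invariant circle are dense in $\Omega$.
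\item[ii)] The set $\Sigma_\mu$ is a Cantor set for transcendental $\mu$ \cite[theorem 2.4]{LR3}. It is suggested there that $\mu=0$ might be the only exception.
\item[iii)] Conjecture B of \cite{LR3} states that $\Omega$ has positive area, and every $\Sigma_\mu$ positive length. Herman \cite[theorem VIII.5.1]{Herman} obtained invariant circles when $\theta$ has bounded partial quotients, but such rotation numbers form a null set.
\item[iv)] Herman conjectured that some element of the Froeschl\'e group, which contains the maps (\ref{eq:F}), has a dense orbit. Lagarias and Rains \cite{LR1,LR3} ask whether one of the maps (\ref{eq:F}) does.
\end{enumerate}

The contents and main results are as follows. Section \ref{section:Background} collects what we need about the circle map. In section \ref{section:CriticalCurves} we treat all generations at once. Every critical word of $\rF$ is a critical word of a rotation, its legal points are described by two inequalities, and an explicit condition decides whether it occurs in the first quadrant (theorem \ref{thm:Words}). One might hope that every critical word of a rotation occurs for $\rF$, on exactly one arc. Both parts of this statement are false: some words do not occur at all (theorem \ref{thm:Words} iv), and the number of legal arcs of a word is unbounded (theorem \ref{thm:Arcs}). We do not obtain an explicit list of the words that occur outside the first quadrant.

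In section \ref{section:Intersections} we show that one half of each critical curve meets the resonances with $0<\theta<1/2$ only at maps of finite order (theorem \ref{thm:Conics}). We then prove both conjectures in i), and answer ii) for all $\mu\ne0$ (theorem \ref{thm:Cantor}).

In section \ref{section:Circles} we prove that $\rF$ is conjugate to a rotation whenever $\theta$ is Diophantine with exponent less than 3, and that this fails at exponent 3 for every $\mu\neq0$ (theorem \ref{thm:Circles}). This proves the conjecture in iii), and answers iv) affirmatively.

\section{Background}\label{section:Background}

\subsection{The circle map}
A \textbf{line} in parameter space will always be a set $\mu=\mathrm{const}$, parametrised by $\nu$. The line $\mu=0$ is the \textbf{diagonal}. The map $z\mapsto-z$ exchanges $\a$ with $\b$, and $L^-$ with $L^+$. We write $(x,y)\wedge(x',y')=xy'-yx'$.

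We label the ray through $e(s)=(\sin2\pi s,-\cos2\pi s)$ by $s$, so that $L^-$ and $L^+$ have labels $0$ and $1/2$. Let $\rf:\R\to\R$ be the lift of the action on rays with $\rf(0)=1/4$. It maps each interval $[j/2,(j+1)/2]$, $j\in\Z$, onto its translate by $1/4$. It is $C^1$ jointly in $s,\a,\b$. If $z_t=(x_t,x_{t-1})=\rF^te(s)$, then for $n\geqslant1$
\begin{equation}\label{eq:Derivatives}
(\rf^n)'(s)=\frac1{|z_n|^2},\qquad
\nabla_{\a,\b}\,\rf^n(s)=-\frac1{2\pi|z_n|^2}
\Bigl(\sum_{\substack{0\leqslant t<n\\ x_t>0}}x_t^2,\ \sum_{\substack{0\leqslant t<n\\ x_t<0}}x_t^2\Bigr).
\end{equation}
The first formula expresses the preservation of area. The second is immediate for $n=1$, and follows in general by the chain rule (cf.~\cite[corollary 13]{RSV}). Two consecutive $x_t$ cannot vanish, so $\partial\rf^n(s)/\partial\nu<0$ for $n\geqslant2$.

We shall use the following known results.
\begin{enumerate}
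\item[(F1)] The derivative $\rf'$ has bounded variation. The rotation number is continuous, non-increasing in $\a$ and $\b$, and maps each line onto $[0,1/2]$. It vanishes if $\max(\a,\b)\geqslant2$, and $\a=2\cos2\pi\theta$ if $\a=\b\in[-2,2]$ \cite[sections 2, 3]{LR1}.
\item[(F2)] If $\rF^n$ maps one boundary ray to the other, it preserves length on that ray. If one boundary ray is periodic, so is the other \cite[theorem 3.4]{LR1}. If the point $(0,1)$ is periodic, then $\rF$ has finite order \cite{BBR}, \cite[theorem 2.3]{LR1}.
\item[(F3)] On any line, an irrational level set of $\theta$ is a point. A rational level set (a \textbf{resonance}) with $0<\theta<1/2$ is a point if and only if $\rF$ has finite order there; we then call it \textbf{pinched}. The set $\Sigma_\mu$ is compact, and consists of the points near which $\theta$ is not constant along the line \cite[theorems 2.1, 3.2]{LR3}.
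\item[(F4)] If $\theta$ is irrational, then either $\rF$ is topologically conjugate to a rotation of the plane, or it has a dense orbit \cite[VIII.2.4]{Herman}; see \cite[section 2]{LR1}.
\end{enumerate}

An \textbf{integral} of $\rF$ is a continuous function $h$ with $h\circ\rF=h$, which is homogeneous of degree two and positive away from the origin. Given an integral, let $\chi(s)$ be the multiple of $\int_0^s dt/h(e(t))$ with $\chi(1)=1$. By (\ref{eq:Derivatives}), $\chi$ is a $C^1$ diffeomorphism with
\begin{equation}\label{eq:Conjugacy}
\chi\circ\rf=\chi+\theta.
\end{equation}
Then $z\mapsto\sqrt{h(z)}\,e^{2\pi i\chi(s)}$, where $s$ labels the ray of $z$, conjugates $\rF$ to a rotation. The level sets of $h$ are invariant circles.

\subsection{Double points}
A \textbf{double point} is a parameter at which $L^-$ and $L^+$ belong to the same periodic orbit of rays. Two critical curves of opposite sign pass through it.

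\begin{lemma}\label{lma:Double}
If $\a\ne\b$, then $\rF$ has finite order if and only if $(\a,\b)$ is a double point.
\end{lemma}

\begin{proof}
At a double point, $\rF$ has finite order by (F2). Conversely, let $\rF$ have finite order, and $\theta=p/q$ in lowest terms. Then $\rf^q=\mathrm{id}+p$, so $\rF^q=\mathrm{Id}$ by (\ref{eq:Derivatives}). If the orbit of $L^-$ avoided $L^+$, the codes of length $q$ on the two sides of $L^-$ would differ in their first letter only. We would then have $MA=\mathrm{Id}=MB$ for some matrix $M$, whence $\a=\b$.
\end{proof}

\section{Critical curves}\label{section:CriticalCurves}

By symmetry, it suffices to deal with orbits that start from $L^-$, and we do so throughout. In this section we put $s_t=\rf^t(0)$ and $(x_t,x_{t-1})=\rF^t(0,-1)$.

\subsection{Chains}
Instead of prescribing a word, we first prescribe only its length $n$ and its \textbf{rank} $k$, the number of half-turns:
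$$
\cK_{n,k}=\{(\a,\b)\in\R^2\,:\,s_n=k/2\},\qquad 1\leqslant k<n.
$$
If $k$ is odd we call $\cK_{n,k}$ a \textbf{chain}.

\begin{lemma}\label{lma:Chains}
The set $\cK_{n,k}$ is a $C^1$ curve which meets every line exactly once. It crosses the diagonal at $\a=\b=2\cos(\pi k/n)$, where $\theta=k/2n$. If $k\geqslant2$, then $\b$ is a strictly decreasing function of $\a$ along it.
\end{lemma}

\begin{proof}
At $\a=\b=2$ we have $x_t=t$, so $s_n<1/2$. At $\a=\b=-2$ we have $x_t=(-1)^{t-1}t$, so $s_n>(n-1)/2$. By (\ref{eq:Derivatives}), these inequalities persist for $\a,\b\geqslant2$ and $\a,\b\leqslant-2$, respectively. Since $\partial s_n/\partial\nu<0$, the first statement follows. On the diagonal $\rF$ is linear, and the second statement follows from (F1). If $k\geqslant2$, then the first $s_t$ to exceed $1/2$ lies in $(1/2,3/4]$, and has $t<n$. So both components of $\nabla s_n$ are negative.
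\end{proof}

\subsection{Critical words}
Let $w=w_0\cdots w_{n-1}$ be a word with $w_0=w_{n-1}=a$. As in \cite{RSV}, a parameter is \textbf{legal} for $w$ if $x_n=0$ and, for $0<t<n$,
$$
x_t\geqslant0\ \text{ when }w_t=a,\qquad x_t\leqslant0\ \text{ when }w_t=b.
$$
It is \textbf{strictly legal} if these inequalities are strict. We call $w$ a \textbf{critical word} if it has a strictly legal point. A \textbf{legal arc} is a connected component of the set of legal points which is not a single point.

The corresponding words for rotations are explicit. Let $\{\cdot\}$ denote the fractional part, and let $\xi\in(0,1/2)$ be irrational, with
\begin{equation}\label{eq:Triangle}
\xi<\{n\xi\}<1-\xi.
\end{equation}
The \textbf{rotational critical word} $w(n,\xi)$ is given by
$$
w_t=a\quad\Longleftrightarrow\quad \{t\xi\}<\{n\xi\},\qquad 0\leqslant t<n.
$$
With it we associate the integer $m=\fl{n\xi}$, and the consecutive terms $p/q<\xi<p'/q'$ of the Farey sequence of order $n-1$. The link between rotational words and Farey intervals is well known (see \cite{AB,RSV2}); the issue here is which of these words $\rF$ realises, and where.

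\begin{theorem}\label{thm:Words}
With the above notation, the following holds.
\begin{enumerate}
\item[i)] Every critical word is a rotational critical word.
\item[ii)] The legal points of $w(n,\xi)$ are the points of the chain $\cK_{n,2m+1}$ at which
\begin{equation}\label{eq:Legal}
\rf^q(0)\geqslant p,\qquad \rf^{q'}(0)\leqslant p'.
\end{equation}
The strictly legal points are those at which both inequalities are strict. Every end-point of a legal arc is a double point, with rotation number $p/q$ or $p'/q'$.
\item[iii)] A word has a strictly legal point with $\a>0$ and $\b>0$ if and only if it is equal to $w(n,\xi)$ for some $n$ and some irrational $\xi$ with
\begin{equation}\label{eq:Quadrant}
2\xi<\{n\xi\}<1-2\xi.
\end{equation}
For any such $\xi$, the point may be chosen to have rotation number $\xi$.
\item[iv)] The rotational critical word $aabaababaaba$ is not a critical word.
\end{enumerate}
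\end{theorem}

\begin{proof}
We make three observations. First, for $t\geqslant1$ the sign of $s_t-j$ depends only on the fraction $j/t$. If $s_t\geqslant j$, then $\theta\geqslant j/t$, and hence $s_{t'}>j'$ for all $j'/t'<j/t$; the same holds with all inequalities reversed. Consequently, if none of $s_1,\ldots,s_N$ is an integer, then there is an irrational $\xi$ with
\begin{equation}\label{eq:Floors}
\fl{s_t}=\fl{t\xi},\qquad 1\leqslant t\leqslant N.
\end{equation}
For the same reason, (\ref{eq:Legal}) is equivalent to
\begin{equation}\label{eq:AllLegal}
\fl{t\xi}\leqslant s_t\leqslant\fl{t\xi}+1,\qquad 0<t<n,
\end{equation}
and the strict versions are equivalent too.

Second, on $\cK_{n,2m+1}$ we have $j+1/2=s_n-(m-j)$. Applying $\rf^{-t}$, we find that
\begin{equation}\label{eq:Reflection}
s_t-(j+\tfrac12)\quad\text{and}\quad (m-j)-s_{n-t}\quad\text{have the same sign.}
\end{equation}

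Third, let $w=w(n,\xi)$, $0<t<n$ and $j=\fl{t\xi}$. Then $\fl{(n-t)\xi}$ equals $m-j$ if $w_t=a$, and $m-j-1$ if $w_t=b$.

We prove ii). Suppose that (\ref{eq:AllLegal}) holds at a point of the chain. If $w_t=a$, then $s_{n-t}\geqslant m-j$, so $s_t\in[j,j+1/2]$ by (\ref{eq:Reflection}). If $w_t=b$, then $s_{n-t}\leqslant m-j$, so $s_t\in[j+1/2,j+1]$. Thus the point is legal, and it is strictly legal if the inequalities are strict.

Conversely, consider a legal point, and let $N_t$ be the number of changes of letter in $w_0\cdots w_t$. If $2s_t\in[N_t,N_t+1]$, then $2s_{t+1}\in[N_t+1/2,N_t+3/2]$, and the sign of $x_{t+1}$ selects the appropriate half of this interval. By induction, $2s_t\in[N_t,N_t+1]$ for $t<n$, and $2s_n=N_{n-1}+1$. By (\ref{eq:Triangle}), a step of length $\xi$ cannot jump over either interval of the partition defining $w$. Hence $\fl{N_t/2}=\fl{t\xi}$ and $N_{n-1}=2m$. So the point lies on the chain and satisfies (\ref{eq:AllLegal}), strictly if it is strictly legal.

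At an end-point of a legal arc, equality holds in one part of (\ref{eq:Legal}). Then $L^-$ is periodic with the stated rotation number, and its orbit contains $L^+$.

We prove i). At a strictly legal point of a word of length $n$ we have $s_n=m+1/2$ for some $m$, and $s_{n\pm1}\in(m,m+1)$. Choose $\xi$ as in (\ref{eq:Floors}), with $N=n+1$. Then $\fl{(n\pm1)\xi}=m$, which gives (\ref{eq:Triangle}). By ii), the point is strictly legal for $w(n,\xi)$, so the two words coincide.

We prove iii). The sign of $\a$ is that of $1/2-\rf^2(0)$, and the sign of $\b$ is that of $1-\rf^2(1/2)$. On $\cK_{n,2m+1}$ these are, respectively, the signs of
\begin{equation}\label{eq:Axes}
s_{n-2}-m\qquad\text{and}\qquad m+1-s_{n+2}.
\end{equation}
So if $\a,\b>0$, we may take $N=n+2$ in the proof of i), and we obtain (\ref{eq:Quadrant}).

Conversely, (\ref{eq:Quadrant}) states that
$$
\frac m{n-2}<\xi<\frac{m+1}{n+2},
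$$
and it implies $n>4m+2$. By lemma \ref{lma:Chains}, the chain crosses the diagonal in the open first quadrant. Let $m\geqslant1$. On the chain $\theta\geqslant m/n>0$, so $\a,\b<2$. Since the chain is a decreasing curve which meets every line, its intersection with the first quadrant is an arc joining $\a=0$ to $\b=0$. By (\ref{eq:Axes}), the rotation numbers at the two ends are $m/(n-2)$ and $(m+1)/(n+2)$. If $m=0$, then the chain is $\a=2\cos(\pi/n)$, and the same values are attained at $\b=2$ and $\b=0$. In either case $\theta=\xi$ at an intermediate point, where (\ref{eq:Legal}) holds strictly.

We prove iv). The given word is $w(12,\xi)$, with $\xi$ close to $0.38$. If $x_{t-1}$ and $x_{t+1}$ have the sign opposite to that of $x_t$, then the recurrence gives
$$
x_{t-2}+x_{t+2}=(\a\b-2)x_t.
$$
At a strictly legal point, the case $t=2$ yields $\a\b<2$, while the case $t=6$ yields $\a\b>2$.
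\end{proof}

The words (\ref{eq:FirstGeneration}) correspond to the Farey intervals
$$
\Bigl(\frac1{\kappa+\ell+1},\frac m{m(\kappa+\ell+1)-1}\Bigr),\qquad
\Bigl(\frac m{m(\kappa+\ell)+1},\frac1{\kappa+\ell}\Bigr),
$$
which have an end-point with unit numerator. Theorem \ref{thm:Words} has no such restriction. For instance, $n=16$ and $3/14<\xi<2/9$ give the critical word $a^3b^2a^2b^3a^2b^2a^2$.

\subsection{Legal arcs}
By theorem \ref{thm:Words} ii), a word has several legal arcs if the rotation number oscillates along its chain. This does happen.

\begin{theorem}\label{thm:Arcs}
Let $\cU$ be a neighbourhood of a point of the diagonal with $|\nu|<2$. For every $N$, there is a critical word with at least $N$ legal arcs contained in $\cU$.
\end{theorem}

For irrational $\xi\in(0,1/2)$, consider the point of the line $\mu$ at which $\theta=\xi$. Let $\rho(\mu,\xi)$ be the mass of $(0,1/2)$ for the unique invariant probability measure of the circle map. This is the density of the letter $a$.

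\begin{lemma}\label{lma:Jump}
Let $p/q\in(0,1/2)$ be in lowest terms, with $q$ odd. For all sufficiently small $\mu\ne0$, the two one-sided limits of $\rho(\mu,\xi)$ at $\xi=p/q$ are $(q+1)/2q$ and $(q-1)/2q$, in some order.
\end{lemma}

\begin{proof}
Let $c_\mu$ be the point of $\cK_{q,2p}$ on the line $\mu$. There both boundary rays are periodic, by (F2). At $c_0$ the map is linearly conjugate to a rotation, and $q$ is odd. So the two orbits are distinct and interlaced, and they divide the circle into $2q$ arcs, $q$ of which make up $(0,1/2)$. The arcs fall alternately into two classes, each permuted cyclically by the map. This configuration persists at $c_\mu$ for small $\mu$. One class has $(q+1)/2$ arcs in $(0,1/2)$, and the other has $(q-1)/2$.

Let $\mu\ne0$. At $c_\mu$ the map $\rF^q$ is linear on each of the $2q$ sectors, and it preserves their sides. If it were the identity on one sector, it would fix both orbits of rays pointwise, and so be the identity on all sectors. This is excluded by lemma \ref{lma:Double}. Hence the zeros of $g=\rf^q-\mathrm{id}-p$ are the end-points of the arcs, and they are simple. Thus $g$ is positive on one class of open arcs, and negative on the other.

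Let $[\nu^-,\nu^+]$ be the resonance $p/q$ on the line $\mu$. It contains $c_\mu$ in its interior, and it shrinks to $c_0$ as $\mu\to0$. Since $g$ decreases strictly with $\nu$, all periodic rays at $\nu^+$ lie in the positive class, and all those at $\nu^-$ lie in the negative class. For small $\mu$, both maps are close to the map at $c_0$, while the arcs of one class remain a definite distance apart. So each periodic orbit has exactly one point in each arc of its class.

It follows that every invariant measure at one of $\nu^\pm$ gives $(0,1/2)$ the mass $(q+1)/2q$, and every invariant measure at the other gives it the mass $(q-1)/2q$. None of them charges $0$ or $1/2$. The lemma follows by taking weak limits of invariant measures.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Arcs}]
By lemma \ref{lma:Chains} we have $|d\nu/d\mu|\leqslant1$ along every chain. So there are $\eps>0$ and an open interval $J\subset(0,1/2)$ such that, if $k/2n\in J$, then the part of $\cK_{n,k}$ with $|\mu|\leqslant\eps$ lies in $\cU$.

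By lemma \ref{lma:Jump}, any subinterval of $J$ contains a smaller interval on which $\rho(\mu,\cdot)-1/2$ has a prescribed sign, for some $\mu>0$ as small as we please. Repeating this, we find an irrational $\xi\in J$ and $\eps>\mu_0>\mu_1>\cdots>\mu_{2N}>0$ such that
$$
\rho(\mu_i,\xi)<1/2\quad(i\text{ even}),\qquad \rho(\mu_i,\xi)>1/2\quad(i\text{ odd}).
$$

Choose $p/q\in J$ in lowest terms, with $q$ even, and let $c_i$ be the point of $\cK_{q,2p}$ on the line $\mu_i$. Let $0=y_0<y_1<\cdots<y_{q-1}<1$ be the orbit of $0$ at $c_i$, modulo one. As $p/q\to\xi$, the uniform measure on this orbit tends to the invariant measure for $(\mu_i,\xi)$, which has no atoms. So, if $p/q$ is close enough to $\xi$, then $y_{q/2}-1/2$ has the sign $(-1)^i$.

Put $n=3q/2$. At $c_i$ we have $s_{q/2}=y_{q/2}+(p-1)/2$, so $s_n-3p/2$ also has the sign $(-1)^i$. Now move along the line from $c_i$ to the chain $\cK_{n,3p}$. Both $s_n$ and $s_q$ decrease strictly with $\nu$. Hence, at the point of the chain with $\mu=\mu_i$,
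$$
s_q<p\quad(i\text{ even}),\qquad s_q>p\quad(i\text{ odd}).
$$

Let $w=w(n,\xi')$, with $\xi'$ irrational and slightly larger than $p/q$. Its chain is $\cK_{n,3p}$, and its Farey interval has the form $(p/q,p'/q')$. By theorem \ref{thm:Words} ii), $w$ is not legal at $\mu_0,\mu_2,\ldots,\mu_{2N}$. Between two consecutive values in this list, the open set $\{s_q>p\}$ of the chain is non-empty and has a boundary point. There $\theta=p/q$, so that $s_{q'}<p'$ nearby. Thus $w$ has strictly legal points, and a legal arc, in each of the $N$ gaps.
\end{proof}

\section{Intersections of curves}\label{section:Intersections}

On a critical curve, the invariant circles are made of arcs of conics if $\theta$ is irrational \cite[theorem 2.2]{LR2}. For rational $\theta$ there may be no invariant circle; a chain can even run inside a resonance, with all orbits unbounded \cite[example 4.3]{LR2}. In that example $\a>\b$. We show that nothing of the kind occurs on the other side of the diagonal.

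\begin{theorem}\label{thm:Conics}
Consider the points of a chain at which $\a\leqslant\b$ and $0<\theta<1/2$.
\begin{enumerate}
\item[i)] At each such point, $\rF$ has a piecewise quadratic integral. In particular, $\rF$ has finite order if $\theta$ is rational.
\item[ii)] There is no arc of such points on which $\theta$ is constant and irrational.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove i). The proof rests on the cancellation between the two boundary rays observed in \cite[theorem 3.3]{LR2}, which we recast as a Hill equation. Let $z_t=\rF^t(0,-1)$, and let $n>0$ be minimal with $z_n\in L^+$. Then $z_n=(0,1)$ by (F2), and $z_0,\ldots,z_{n+1}$ lie on distinct rays.

We work on the universal cover of the punctured plane, to which $\rF$ lifts by means of $\rf$. Consider continuous functions $u$ on the cover which are linear on sectors. As we cross the ray of $z$ anticlockwise, the linear form representing $u$ changes by $\beta_u(z)\,(z\wedge\cdot\,)$, for some number $\beta_u(z)$. Off the boundary rays we have $\beta_{u\circ\rF}(z)=\beta_u(\rF z)$. From $A-B=(\a-\b)\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ we also obtain
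\begin{equation}\label{eq:Jumps}
\begin{aligned}
\beta_{u\circ\rF}(z_0)&=\beta_u(z_1)+(\a-\b)u(z_1),\\
\beta_{u\circ\rF}(z_n)&=\beta_u(z_{n+1})+(\b-\a)u(z_{n+1}).
\end{aligned}
\end{equation}
Let $V$ be the space of functions $u$ such that
$$
\beta_u(z)=(\b-\a)u(z)\quad\text{at all lifts $z$ of } z_1,\ldots,z_n,
$$
with $\beta_u=0$ on all other rays. By (\ref{eq:Jumps}), $V$ is invariant under composition with $\rF$. It is also invariant under deck transformations.

Write $v(\varphi)=u(e(\varphi/2\pi))$. Then $u\in V$ means that $v''+v=0$, except that $v'$ jumps by $(\b-\a)|z_t|^2v$ at the ray of $z_t$. So $V$ has dimension two, and Wronskians are constant. If $v(\varphi_0)=0$ and $v'(\varphi_0+)=1$, then for $\varphi>\varphi_0$
$$
v(\varphi)=\sin(\varphi-\varphi_0)+\sum_{\varphi_0<\varphi_j<\varphi}\gamma_j\,v(\varphi_j)\sin(\varphi-\varphi_j),
$$
where the $\varphi_j$ are the jump points, and $\gamma_j\geqslant0$ because $\b\geqslant\a$. By induction $v>0$ on $(\varphi_0,\varphi_0+\pi)$. Hence the zeros of a non-zero element of $V$ are at least half a turn apart.

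Let $u_1,u_2$ be a basis of $V$ with unit Wronskian, and put
$$
h=u_1\cdot(u_2\circ\rF)-u_2\cdot(u_1\circ\rF).
$$
This function does not depend on the choice of such a basis. Composition with $\rF$, or with a deck transformation, produces another such basis, since these maps preserve area. Hence $h$ descends to the plane, and $h\circ\rF=h$. It is quadratic on each sector between the rays of $z_1,\ldots,z_n$.

Suppose that $h$ vanishes on a ray $s$. Then it vanishes on all rays $\rf^t(s)$. So, for each $t$, some non-zero $u\in V$ vanishes on both $\rf^t(s)$ and $\rf^{t+1}(s)$. As $\theta>0$, this gives $\rf^{t+1}(s)-\rf^t(s)\geqslant1/2$ for all $t$, contrary to $\theta<1/2$. Therefore $|h|$ is an integral.

We prove ii). Near a point of the chain with irrational $\theta$ and $\a<\b$, the code and the cyclic order of $z_0,\ldots,z_{n+1}$ do not change along the chain. There the chain is an analytic curve, and the vectors $z_t$ and the coefficients of $h$ on each sector vary analytically along it. By (\ref{eq:Conjugacy}),
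$$
\theta=\int_0^{1/4}\frac{ds}{h(e(s))}\Big/\int_0^1\frac{ds}{h(e(s))},
$$
so $\theta$ is analytic too. An arc on which $\theta$ is constant and irrational can therefore be prolonged, with the same value of $\theta$, as far as the diagonal. But there $\theta$ is rational, by lemma \ref{lma:Chains}.
\end{proof}

Next we show that double points are plentiful in the plane, but sparse on each line. Two fractions $p/q$ and $p'/q'$ are Farey neighbours if $|p'q-pq'|=1$.

\begin{theorem}\label{thm:Cantor}
The following holds.
\begin{enumerate}
\item[i)] The double points are dense in $\Omega$. In particular, so are the maps of finite order.
\item[ii)] On a line with $\mu\ne0$, the resonances of two Farey neighbours in $(0,1/2)$ cannot both be pinched.
\item[iii)] For every $\mu\ne0$, the set $\Sigma_\mu$ is a Cantor set.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove i). On the diagonal $\Sigma_0=[-2,2]$, and the double points $2\cos(\pi k/n)$, with $k$ odd, are dense. By symmetry, it remains to consider a point of $\Omega$ with $\a<\b$. By (F3), any neighbourhood of it in its line contains an interval $[\nu_1,\nu_2]$ with $1/2>\theta(\nu_1)>\theta(\nu_2)>0$. For large $n$, the quantity $\rf^n(0)$ varies by more than one over this interval. So the interval contains a point of a chain. By theorem \ref{thm:Conics} ii), this point either has rational $\theta$, or is a limit of points of the chain with rational $\theta$. Such points are double points, by theorem \ref{thm:Conics} i) and lemma \ref{lma:Double}.

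We prove ii). Suppose that both $p/q$ and $p'/q'$ are pinched, with $p'q-pq'=1$, and let $\rf$ and $g$ be the corresponding lifts. By lemma \ref{lma:Double} there are integers $n,m$ with
$$
\rf^n(0)=m+\tfrac12,\qquad \rf^{q-n}(\tfrac12)=p-m,\qquad 0<n<q.
$$
A single step does not join the boundary rays, so $n\geqslant2$ and $q-n\geqslant2$. The map $g$ has the smaller value of $\nu$, and hence
$$
g^n(0)>m+\tfrac12,\qquad g^{q-n}(\tfrac12)>p-m.
$$
With $y=g^{n-q}(0)+p-m$, these inequalities read
$$
y<\tfrac12<g^q(y)-p.
$$
Now $g$ is conjugate to the translation by $p'/q'$, and $qp'/q'-p=1/q'$. So $y$ and $g^q(y)-p$ are consecutive points of the set $\{g^t(0)+j\,:\,t,j\in\Z\}$. Therefore $1/2$ does not belong to this set, contrary to lemma \ref{lma:Double}.

We prove iii). By (F3) and the continuity of $\theta$, the set $\Sigma_\mu$ is compact and non-empty, and has no isolated points. If it contained an interval, then all resonances in some open interval of rotation numbers would be pinched. This contradicts ii), since every interval contains a pair of Farey neighbours.
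\end{proof}

\section{Invariant circles}\label{section:Circles}

Let $\cD_\tau$ be the set of numbers $\xi$ for which there is $\gamma>0$ with $|\xi-p/q|\geqslant\gamma q^{-\tau}$ for all fractions $p/q$. For $\tau>2$ this set has full measure.

\begin{theorem}\label{thm:Circles}
The following holds.
\begin{enumerate}
\item[i)] If $\theta\in\cD_\tau$ with $\tau<3$, then $\rF$ has an integral, and so is conjugate to a rotation of the plane.
\item[ii)] For every $\mu$, any open interval meeting $\Sigma_\mu$ contains a set of positive measure on which $\rF$ is conjugate to an irrational rotation. Hence these parameters, and therefore $\Omega$, have positive area.
\item[iii)] For every $\mu\ne0$, the points at which $\theta\in\cD_3$ and $\rF$ has a dense orbit are dense in $\Sigma_\mu$.
\end{enumerate}
\end{theorem}

For circle diffeomorphisms of class $C^{2+\mathrm{Lip}}$, smooth linearisation in the range $\tau<3$ is due to Khanin and Teplinsky \cite{KT}. Their theorem does not apply here, because $\rf''$ is discontinuous if $\a\ne\b$. We follow their strategy of comparing consecutive scales and bootstrapping, with wedge products in place of cross-ratios. The passage from i) to ii) is an argument of Herman \cite{HermanMeasure}.

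\subsection{Approximate integrals}
Let $\theta$ be irrational, with convergents $p_k/q_k$, and put $\delta_k=|q_k\theta-p_k|$. Let $I_k(s)$ be the interval with end-points $s$ and $\rf^{q_k}(s)-p_k$, and let $l_k=\max_s|I_k(s)|$. We write $\asymp$ for equality up to factors bounded above and below, uniformly in $k$ and $s$.

By (F1), Denjoy's theory applies (see \cite[sections 3.1, 3.2]{KT}). Thus $l_k\to0$ and $(\rf^{q_k})'\asymp1$. The intervals $\rf^t(I_k(s))$, $0\leqslant t<q_{k+1}$, have disjoint interiors modulo one; together with $\rf^t(I_{k+1}(s))$, $0\leqslant t<q_k$, they cover the circle. The mean of $|I_k(s)|$ for the invariant measure is $\delta_k$.

For large $k$ we define
$$
W_k(z)=|z\wedge\rF^{q_k}z|.
$$
By (\ref{eq:Derivatives}) we have $|\rF^{q_k}z|\asymp|z|$, and so $W_k(e(s))\asymp|I_k(s)|$.

\begin{lemma}\label{lma:Ratio}
We have $W_k\circ\rF=(1+O(l_k))W_k$. Moreover, there are constants $\lambda_k$ such that $W_{k+1}/W_k=\lambda_k+O(l_k)$, uniformly on the punctured plane.
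\end{lemma}

\begin{proof}
For $z=(x,y)$ and $z'=(x',y')$ we have
$$
\rF z\wedge\rF z'-z\wedge z'=\phi(x)x'-x\phi(x').
$$
The right-hand side vanishes unless $xx'<0$, in which case it is $\pm(\a-\b)xx'$. If $z$ and $z'$ form an acute angle $\alpha$ and $xx'<0$, then $|xx'|\leqslant|z||z'|\sin^2\alpha=|z\wedge z'|\sin\alpha$. This proves the first statement.

Put $G=\rF^{q_k}$ and $H=\rF^{q_{k+1}}$. Fix $s$, and let $S_r$ be the narrow sector bounded by the rays of $G^{-r}e(s)$ and $G^re(s)$. It consists of $2r$ intervals of type $I_k$, whose lengths are comparable for $r\leqslant3$. Both $G$ and $H$ map $S_r$ into $S_{r+1}$. The sectors $\rF^tS_2$ have width at most $4l_k$, and at most 16 of those with $0\leqslant t<q_{k+1}$ contain a boundary ray. Therefore
\begin{equation}\label{eq:Wedge}
\rF^tz\wedge\rF^tz'=(1+O(l_k))\,z\wedge z',\qquad z,z'\in S_2,\quad 0\leqslant t\leqslant q_{k+1}.
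\end{equation}

We now use the linear coordinates in which $e(s)=(1,0)$ and $e(s+1/4)=(0,1/|I_k(s)|)$; the term `unit vector' still refers to the old norm. This change multiplies all wedge products by the same factor. In the new coordinates the unit vectors of $S_3$ are bounded, and the two extreme unit vectors of $S_1$, or of $S_2$, have wedge product $\asymp1$ in modulus. Also $|z\wedge Gz|\asymp1$ for unit vectors $z\in S_1$.

Let $v_1,v_2$ be the extreme unit vectors of $S_2$, and let $\bar H$ be the linear map which agrees with $H$ on them. It is bounded, and $\det\bar H=1+O(l_k)$ by (\ref{eq:Wedge}). For a unit vector $z\in S_2$, formula (\ref{eq:Wedge}) gives $(Hz-\bar Hz)\wedge\bar Hv_i=O(l_k)$ for $i=1,2$. Hence $Hz=\bar Hz+O(l_k)$. In the same way $Gz=\bar Gz+O(l_k)$, for a bounded linear map $\bar G$. Evaluating the identity $GH=HG$ at the extreme vectors of $S_1$, we obtain
$$
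\bar G\bar H-\bar H\bar G=O(l_k).
$$

Let $G_0$ and $H_0$ be the traceless parts of $\bar G$ and $\bar H$. Since $z\wedge G_0z=z\wedge\bar Gz$, we have $\|G_0\|\asymp1$. On traceless $2\times2$ matrices, the commutator is the vector product of $\R^3$ followed by a fixed linear isomorphism. It follows that $H_0=\lambda G_0+O(l_k)$ for some bounded $\lambda$. Thus $z\wedge Hz=\lambda\,z\wedge Gz+O(l_k)$ for unit vectors $z\in S_1$, and
$$
W_{k+1}/W_k=|\lambda|+O(l_k)\qquad\text{on }S_1.
$$
The sectors $\rF^tS_1$, $0\leqslant t<q_{k+1}$, cover the plane. By (\ref{eq:Wedge}), with $z'=Gz$ and $z'=Hz$, the estimate carries over to each of them.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Circles} i) and ii)]
We prove i). Let $\omega_k\asymp\delta_k$ be the mean of $W_k(e(s))$ for the invariant measure, and put $h_k=W_k/\omega_k$. The ratio $\omega_{k+1}/\omega_k$ is a weighted mean of $W_{k+1}/W_k$. So lemma \ref{lma:Ratio} gives
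\begin{equation}\label{eq:hk}
h_{k+1}/h_k=1+O(l_k\delta_k/\delta_{k+1}).
\end{equation}
The maximum of $h_k$ on the unit circle is $\asymp l_k/\delta_k$. By (\ref{eq:hk}), it increases by $O(l_k^2/\delta_{k+1})$ at each step. Hence, for all large $k_0$ and all $k>k_0$,
\begin{equation}\label{eq:lk}
l_k\leqslant C\delta_k\Bigl(\frac{l_{k_0}}{\delta_{k_0}}+\sum_{k_0\leqslant j<k}\frac{l_j^2}{\delta_{j+1}}\Bigr),
\end{equation}
with $C$ independent of $k_0$. We may assume that $\alpha=\tau-1\in[1,2)$. The Diophantine condition gives $\delta_j^\alpha=O(\delta_{j+1})$, and we always have $\delta_{j+2}<\delta_j/2$.

First we show that $l_k=O(\delta_k^\sigma)$ for some $\sigma>0$. Let $0<\sigma\leqslant1/2$ and $y_k=l_k\delta_k^{-\sigma}$. We have $l_j^2\delta_{j+1}^{-\sigma}=O(l_j^{2-\alpha}y_j^\alpha)$, and $\sum_{j<k}(\delta_k/\delta_{j+1})^{1-\sigma}=O(1)$. So (\ref{eq:lk}) yields
$$
y_k\leqslant C_1\bigl(y_{k_0}+\max_{k_0\leqslant j<k}l_j^{2-\alpha}y_j^\alpha\bigr),
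$$
with $C_1\geqslant1$ independent of $\sigma$ and $k_0$. Choose $k_0$ so that $l_j^{2-\alpha}(2C_1)^\alpha\leqslant1$ for $j\geqslant k_0$. Then choose $\sigma$ so small that $y_{k_0}\leqslant1$. By induction, $y_k\leqslant2C_1$ for all $k\geqslant k_0$.

Now, if $l_j=O(\delta_j^\sigma)$, then $l_j^2/\delta_{j+1}=O(\delta_{j+1}^{2\sigma/\alpha-1})$. If $2\sigma/\alpha<1$, then (\ref{eq:lk}) improves the exponent $\sigma$ to $2\sigma/\alpha$. After finitely many steps we have $2\sigma/\alpha>1$ (we decrease $\sigma$ slightly to avoid equality). The sum in (\ref{eq:lk}) is then bounded, and $l_k=O(\delta_k)$.

The error in (\ref{eq:hk}) is therefore $O(\delta_k^{2-\alpha})$, which is summable. So $h_k$ converges uniformly on the unit circle to a positive continuous function. By the first statement of lemma \ref{lma:Ratio}, the limit is an integral.

We prove ii). We may assume that the interval is bounded. Let $E$ be the set of its points at which $\theta\in\cD_{5/2}$. By (F3), $\theta(E)$ has positive measure. For $\nu_0\in E$, let $\chi$ be the conjugacy (\ref{eq:Conjugacy}) at $\nu_0$. In the coordinate $\chi$, the map at $\nu$ differs from the translation by $\theta(\nu_0)$ by $O(|\nu-\nu_0|)$. Hence $|\theta(\nu)-\theta(\nu_0)|\leqslant C(\nu_0)|\nu-\nu_0|$ throughout the interval. Thus $E$ is a countable union of sets on which $\theta$ is Lipschitz, and it cannot be null. The statement about area follows from Fubini's theorem.
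\end{proof}

\subsection{Dense orbits}
It remains to show that the exponent 3 cannot be reached. If it could, the orbit of $L^-$ would pass very near $L^+$ at every scale, and this is possible only on a critical curve.

\begin{proof}[Proof of theorem \ref{thm:Circles} iii)]
Fix $\mu\ne0$ and an open interval of rotation numbers. Let $X$ be the set of numbers whose continued fraction starts with a fixed block, after which the partial quotient following any convergent $p/q$ is at most $q$. Then $X$ is a compact subset of $\cD_3$, and we choose the block so that $X$ lies in the given interval. For $\xi\in X$, let $\rf_\xi$ be the map on the line $\mu$ with rotation number $\xi$; it depends continuously on $\xi$. By (F3), it suffices to reach a contradiction from the assumption that none of the corresponding maps $\rF$ has a dense orbit.

By (F4), (\ref{eq:Derivatives}) and the Gottschalk--Hedlund theorem \cite[section 2.9]{KH}, each $\rf_\xi$ then has a $C^1$ conjugacy $\chi_\xi$ as in (\ref{eq:Conjugacy}), with $\chi_\xi(0)=0$ and $\chi_\xi'>0$. By unique ergodicity, $\chi_\xi'$ is the uniform limit of $N^{-1}\sum_{t<N}(\rf_\xi^t)'$. So the map $\xi\mapsto\chi_\xi'\in C^0$ is a pointwise limit of continuous maps, and by Baire's theorem it has a point of continuity. Hence for every small $\eps>0$ there is a cylinder $X_\eps\subset X$, obtained by lengthening the initial block, on which
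$$
\chi_\xi'\asymp1,\qquad \|\chi_\xi'-\chi_{\xi'}'\|_\infty\leqslant\eps.
$$
Here and below, the implied constants do not depend on $\eps$. All denominators will be taken large, depending on $\eps$.

For $v=(n,m)\in\Z^2$ and $\xi\in X_\eps$ put $E_\xi(v)=\rf_\xi^n(0)-m-1/2$. Then
\begin{equation}\label{eq:E}
|E_\xi(v)|\asymp|n\xi-m-\chi_\xi(\tfrac12)|,\qquad
|E_\xi(v)-E_{\xi'}(v)|\asymp|n||\xi-\xi'|,
\end{equation}
where the lower bound in the second formula requires $|n|\geqslant2$. Indeed, let $\nu,\nu'$ be the parameters of $\xi,\xi'$. By (\ref{eq:Derivatives}), in the coordinate $\chi_\xi$ the map $\rf_{\xi'}^2$ differs from the translation by $2\xi$ by an amount of constant sign and size $\asymp|\nu-\nu'|$. For $\rf_{\xi'}$ itself, the sign (in the weak sense) and the upper bound are the same. Iterating, forwards or backwards, we obtain the second formula with $|\nu-\nu'|$ in place of $|\xi-\xi'|$. Letting $n\to\infty$ shows that these two quantities are comparable.

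\smallskip
\emph{Step 1.} Let $p/q$ be a convergent of $\xi\in X_\eps$ which is followed by the partial quotient $q$, so that $|q\xi-p|<q^{-2}$. We claim that
\begin{equation}\label{eq:Near}
E_\xi(n,m)=O(\sqrt\eps/q)\qquad\text{for some $m$ and some }0<n<q.
\end{equation}
Put $P(x)=z\wedge\rF^qz$, with $z=(x,-1)$ and $|x|\leqslant1/q$. Near $0$, the function $\chi_\xi'$ varies by $O(\eps)$. So on these rays $(\rf_\xi^q)'=1+O(\eps)$ and
$$
\rf_\xi^q(s)-s-p=(1+O(\eps))\,(q\xi-p)/\chi_\xi'(0).
$$
It follows that $P(x)=P(0)+O(\eps q^{-2})$.

Let $l\leqslant1/q$, and suppose that no $\rF^tz$ with $|x|\leqslant l$ and $0<t<q$ lies on a boundary ray. Then $\rF^q=MA$ for $0\leqslant x\leqslant l$, and $\rF^q=MB$ for $-l\leqslant x\leqslant0$, with the same matrix $M$. On these two intervals $P$ is given by two quadratic polynomials, whose leading coefficients are $O(\eps q^{-2}l^{-2})$. The polynomials differ by $(\a-\b)\,x\,\bigl(z\wedge\rF^q(0,-1)\bigr)$, and $\rF^q(0,-1)$ is close to $(0,-1)$. So their leading coefficients differ by approximately $|\a-\b|$, and $l=O(\sqrt\eps/q)$.

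Hence, for small $\eps$, there are $s=O(\sqrt\eps/q)$ and $0<n<q$ with $\rf_\xi^n(s)\in\frac12\Z$. This value is not an integer, because the distance of $n\xi$ from $\Z$ exceeds $1/2q$. The claim follows.

\smallskip
\emph{Step 2.} Choose $\eta\in X_\eps$, with all but finitely many partial quotients in $\{1,2\}$, such that $E_\eta$ never vanishes. This is possible because there are uncountably many candidates, and each $v$ excludes at most one. Let $p_k/q_k$ be the convergents of $\eta$, and $r_k=(q_k,p_k)$. For large $k$, choose $\xi_k\in X_\eps$ having the convergent $p_k/q_k$, followed by the partial quotient $q_k$. Then
$$
|\xi_k-\eta|=O(q_k^{-2}),\qquad |\xi_k-\xi_{k+1}|\asymp q_k^{-2}.
$$

Let $v_k$ be the vector given by (\ref{eq:Near}) for $\xi_k$. By (\ref{eq:E}), $E_\eta(v_k)=O(1/q_k)$. So $v_{k+1}-v_k=(n,m)$ satisfies $n=O(q_k)$ and $n\eta-m=O(1/q_k)$. It therefore has bounded coordinates in the basis $r_k,r_{k+1}$ of $\Z^2$. Thus there are bounded integers $i,j$ with
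$$
v_k':=v_k+ir_k=v_{k+1}+jr_{k+1}.
$$
Adding $r_k$ to the argument of $E_{\xi_k}$ changes its value by $O(q_k^{-2})$, and likewise for $k+1$. So both $E_{\xi_k}(v_k')$ and $E_{\xi_{k+1}}(v_k')$ are $O(\sqrt\eps/q_k)$. By (\ref{eq:E}), the first component of $v_k'$ is $O(\sqrt\eps\,q_k)$, and hence
$$
E_\eta(v_k')=O(\sqrt\eps/q_k).
$$
If $\eps$ is small enough, then $v_{k+1}'-v_k'=(n,m)$ satisfies $|n|<q_k$ and $|n\eta-m|<1/2q_k$, which forces $(n,m)=(0,0)$. So $v_k'$ is eventually constant, and $E_\eta$ vanishes at that vector. This is the required contradiction.
\end{proof}

\end{document}
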